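\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{remark}
\newtheorem{Rk}[The]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{\large\textbf{HYPERSCALING AND CLUSTER VOLUMES FOR THE\\
CRITICAL ISING MODEL IN THREE DIMENSIONS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove hyperscaling for the critical nearest-neighbour Ising model on $\Z^3$, assuming only that the exponent $\eta$ of its two-point function exists. The renormalized coupling constant at scale $r$ cannot decay like a negative power of $r$. Moreover, along a sequence of scales, the largest Fortuin--Kasteleyn cluster in a box of radius $r$ has volume $r^{\frac{5-\eta}{2}+o(1)}$ with probability tending to one. This is the counterpart, for an interacting model, of the volume exponent found by Drewitz, Pr\'evost and Rodriguez for the Gaussian free field on metric graphs. On $\Z^4$ both results are unconditional, with volume exponent $3$. The proof applies a second moment inequality for random currents in the complement of a random cluster, and thereby carries non-intersection estimates across scales with summable errors.
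\end{abstract}

\section{Introduction}\label{sec:intro}

Below the upper critical dimension, critical exponents are expected to obey \emph{hyperscaling} relations, in which the dimension appears explicitly. For nearest-neighbour models these relations are well understood in the plane \cite{Kes,DCM}, and they fail in high dimensions \cite{Aiz,Fro}. In between, they have been derived for Bernoulli percolation from unproven assumptions on crossing probabilities \cite{BCKS}, and they are known for certain long-range models \cite{Hut}. For the Ising model on $\Z^3$ the question dates back at least to the 1970s, when series expansions were read as evidence of a small violation \cite{Bak}.

One three-dimensional model for which hyperscaling is a theorem is the Gaussian free field on the metric graph. Drewitz, Pr\'evost and Rodriguez \cite{DPR} showed that for $d=3,4,5$ its largest sign cluster in a box of radius $r$ has volume of order $r^{(d+2)/2}$. We refer to \cite{CDiic,DPR2} for related volume estimates, to \cite{CDscal} for the scaling limit, and to \cite{Gao} for $d=6$. These sign clusters are the Fortuin--Kasteleyn (FK) clusters of a Gaussian spin system \cite{LW}, and their analysis depends on exact formulas which disappear once the spins interact. In this article we obtain the volume exponent for the FK clusters of the Ising model.

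Let $\langle\cdot\rangle$ be the Gibbs state of the nearest-neighbour Ising model on $\Z^d$, $d\ge3$, at the critical inverse temperature. It is unique by \cite{ADS}. Let $\P$ be the law of the associated critical FK percolation, whose clusters are almost surely finite. The spins are obtained by giving the clusters independent uniform signs, see \cite{Gri}. With $\Lambda_r=[-r,r]^d\cap\Z^d$, set
\begin{equation}\label{eq:chiM}
\chi(r)=\sum_{x\in\Lambda_r}\langle\sigma_0\sigma_x\rangle,\qquad
M_r=\max\big\{|\K\cap\Lambda_r|:\ \K\text{ is an FK cluster}\big\}.
\end{equation}
Unlike in \cite{DPR}, connections may leave the box. We say that \emph{$\eta$ exists} if
\begin{equation}\label{eq:eta}
\chi(r)=r^{2-\eta+o(1)}\quad\text{as }r\to\infty.
\end{equation}
Duminil-Copin and Panis \cite{DCP} proved that \eqref{eq:eta} holds with $\eta=0$ when $d=4$. When $d=3$ the existence of $\eta$ is open, and its value can only lie in $[0,\frac12]$, again by \cite{DCP}. Our first result expresses the volume exponent in terms of $\eta$.

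\begin{The}\label{T:vol}
Let $d=3$ and assume that $\eta$ exists, or let $d=4$. Set $d_f=\frac{d+2-\eta}{2}$. Then, for every $\eps>0$,
\begin{equation}\label{eq:vol}
\limsup_{r\to\infty}\P\big(r^{d_f-\eps}\le M_r\le r^{d_f+\eps}\big)=1.
\end{equation}
\end{The}

The upper bound on $M_r$ is elementary, see Proposition~\ref{P:upper}. The same elementary computation gives only the exponent $2-\eta$ as a lower bound. The content of the theorem is that the upper bound is attained. In terms of exponents it reads as follows.

\begin{Cor}\label{C:df}
Under the assumptions of Theorem~\ref{T:vol}, if $\log M_r/\log r$ converges in probability to a constant, or if $\log\E[M_r]/\log r$ converges, then the limit is
\[
d_f=\tfrac{5-\eta}{2}\ \text{ for }d=3,\qquad d_f=3\ \text{ for }d=4.
\]
\end{Cor}

Setting $\eta=0$ gives back the exponent $\frac{d+2}{2}$ of \cite{DPR}. The numerical value $\eta\approx0.0363$ of \cite{KPSV} gives $d_f\approx2.482$ on $\Z^3$.

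\bigskip
Theorem~\ref{T:vol} follows from a stronger statement about the spins. Let $X_r=\sum_{x\in\Lambda_r}\sigma_x$. The \emph{renormalized coupling constant}, or Binder cumulant, at scale $r$ is
\begin{equation}\label{eq:g}
g(r)=\frac{3\langle X_r^2\rangle^2-\langle X_r^4\rangle}{\langle X_r^2\rangle^2}\in[0,2].
\end{equation}
It measures how far $X_r$ is from being Gaussian. Hyperscaling for the Ising model is the assertion that $g$ has decay exponent zero. This is the form, at the critical point, of the classical relation $2\Delta_4=d\nu+\gamma$. It fails for $d\ge5$, where $g(r)\le Cr^{4-d}$ \cite{Aiz,Fro}. For $d=4$, Aizenman and Duminil-Copin \cite{ADC} proved that $g(r)\le C(\log r)^{-c}$. For $d=3$, the non-Gaussian $\varphi^4_3$ fields constructed for instance in \cite{BFS} are weakly coupled, and give no information on the critical Ising model. To our knowledge, polynomial decay of $g$ had not been excluded for $d=3$ or $d=4$.

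\begin{The}\label{T:hyper}
Let $d=3$ and assume that $\eta$ exists, or let $d=4$. Then
\begin{equation}\label{eq:hyper}
\limsup_{r\to\infty}\frac{\log g(r)}{\log r}=0.
\end{equation}
In particular, if $g(r)=r^{-\omega+o(1)}$ for some $\omega$, then $\omega=0$.
\end{The}

The existence of $\eta$ can be replaced by a weaker growth condition on $\chi$, see Corollary~\ref{C:main}. Both theorems are statements about exponents. We do not prove that $\limsup g(r)>0$ on $\Z^3$, which would be needed to rule out a Gaussian scaling limit altogether. What \eqref{eq:hyper} shows is that such a limit could not be approached at a polynomial rate.

\bigskip
Let us describe the proof of Theorem~\ref{T:hyper}. By a formula of Aizenman \cite{Aiz}, $g(r)/2$ is the probability that two independent random currents, with sources spread over $\Lambda_r$, are connected to each other. The size of the cluster of a \emph{double} current is given by the switching lemma, and for $d=3,4$ two such clusters are large enough to meet. This does not bound $g$ from below, because the cluster of a \emph{single} current might be much thinner.

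Suppose that $g$ decays polynomially. Two currents started from nearby points should then meet at scale $2^k$ with probability about $g(2^k)$, which is summable. So they should avoid each other forever with positive probability. If they do, they can be joined into a single current, and it follows that single currents are as large as double ones. But then two single currents do meet, which is a contradiction.

The first step of this reasoning has a gap. The quantity $g(2^k)$ concerns currents that \emph{end} at distance $2^k$. We need currents that go much further, and these could be far thicker at scale $2^k$. The gap is closed in Section~\ref{sec:avoid}. We freeze the cluster of one current and work in its complement $H$. A second moment computation in $H$ bounds the two-point function to a distant target from below by an average of two-point functions to $K$ closer targets, with weights that sum to \emph{one}. The error is $O(1/K)$, plus a term that involves four points in general position and is therefore controlled by $g$. Since the weights sum to one, the errors simply add up under iteration, and their sum is small.

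The closest earlier work is \cite{ADC}. From it we take the bound of Lemma~\ref{L:twopt}, and the idea that a count of cluster points averaged over $K$ scales has variance $O(1/K)$, which is used there to prove mixing. The new step is to use this count in the random graph $H$, in the linear form of Lemma~\ref{L:second}. The dimension enters through the divergence of the bubble diagram, proved in \cite{DCP}.

\bigskip
Section~\ref{sec:setup} fixes notation and states the general form of our result. Section~\ref{sec:prep} collects estimates on the two-point function and on currents. Section~\ref{sec:avoid} proves the avoidance estimate, Proposition~\ref{P:avoid}. All remaining proofs are in Section~\ref{sec:proofs}.

Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $d$ and, whenever condition \eqref{eq:P} below is assumed, on that condition. Constants $c_L,C_L$ may also depend on $L$.

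\section{Setup and main results}\label{sec:setup}

Throughout, $d\ge3$, $\beta=\beta_c(d)$, and $|x|$ is the supremum norm. For a finite subgraph $H$ of $\Z^d$, let $\langle\cdot\rangle_H$ be the Ising measure on $H$ with free boundary conditions, that is, with weights $\exp\{\beta\sum_{xy\in E(H)}\sigma_x\sigma_y\}$. These measures converge to $\langle\cdot\rangle$ as $H\uparrow\Z^d$. We write
\[
G_H(x,y)=\langle\sigma_x\sigma_y\rangle_H,\qquad G(x,y)=G(y-x)=\langle\sigma_x\sigma_y\rangle,
\]
with the convention that $G_H(x,y)=0$ if $x$ or $y$ is not a vertex of $H$. By Griffiths' inequality, $0\le G_H\le G_{H'}\le G$ when $H\subset H'$. For a set of vertices $A$, the graph $H\setminus A$ is obtained by deleting $A$ and all edges touching it. Let
\[
U(x,y,z,t)=G(x,y)G(z,t)+G(x,z)G(y,t)+G(x,t)G(y,z)-\langle\sigma_x\sigma_y\sigma_z\sigma_t\rangle
\]
be the negative of the four-point Ursell function, and define $U_H$ in the same way. The function $U$ is symmetric in its four arguments, and $0\le U(x,y,z,t)\le2G(x,y)G(z,t)$ by \eqref{eq:U} below. For real $r\ge1$ set
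\[
V(r)=\langle X_r^2\rangle=\sum_{x,y\in\Lambda_r}G(x,y),\qquad B(r)=\sum_{x\in\Lambda_r}G(x)^2,
\]
so that
\begin{equation}\label{eq:gU}
g(r)=V(r)^{-2}\sum_{x,y,z,t\in\Lambda_r}U(x,y,z,t).
\end{equation}

Our only assumption is that $\chi$ has no long plateaus. For $\delta\in(0,1)$, it reads
\begin{equation}\label{eq:P}\tag{$P_\delta$}
\text{there is }\kappa\in(0,1)\text{ such that }\chi(r)\ge r^{\kappa}\chi(r^{1-\delta})\text{ for all large }r.
\end{equation}
If \eqref{eq:eta} holds with $\eta<2$, then \eqref{eq:P} holds for every $\delta\in(0,1)$.

\begin{The}\label{T:main}
Let $d\ge3$ and assume \eqref{eq:P} for some $\delta\in(0,1)$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $g(r)>r^{-(d+3)\delta}$ for arbitrarily large $r$;
\item[(ii)] there is $c>0$ such that $\displaystyle g(3r)\ge c\,\frac{\chi(r)^2}{r^dB(4r)}$ for all large $r$.
\end{enumerate}
\end{The}

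We use the following results of \cite{DCP}:
\begin{gather}
\lim_{r\to\infty}B(r)=\infty\quad\text{if }d\in\{3,4\},\label{eq:bubble}\\
G(x)\ge\frac{c}{|x|^2\log|x|}\quad\text{if }d=4\text{ and }|x|\ge2.\label{eq:lower4}
\end{gather}
Under \eqref{eq:bubble} the second alternative implies the first, which gives:

\begin{Cor}\label{C:main}
Let $d\in\{3,4\}$ and assume \eqref{eq:P}. Then $g(r)>r^{-(d+3)\delta}$ for arbitrarily large $r$.
\end{Cor}

We end this section with the easy half of Theorem~\ref{T:vol}. It is the same computation as \cite[Proposition~2.4]{DPR}.

\begin{Prop}\label{P:upper}
For all $r\ge1$, one has $\E[M_r^2]\le V(r)$.
\end{Prop}

\begin{proof}
We have $M_r^2\le\sum_\K|\K\cap\Lambda_r|^2$. The right-hand side counts the pairs of points of $\Lambda_r$ lying in the same cluster, and $x,y$ lie in the same cluster with probability $G(x,y)$.
\end{proof}

\section{Some preparation}\label{sec:prep}

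\subsection{The two-point function}

We need two consequences of reflection positivity. The first is the Messager--Miracle-Sol\'e inequality \cite{MMS}: $G(x)$ is even and non-increasing in the absolute value of each coordinate, and $G(|x|_1e_1)\le G(x)\le G(|x|e_1)$. The second is the sliding-scale infrared bound \cite[Theorem~5.6]{ADC}:
\begin{equation}\label{eq:sliding}
\chi(R)\le C(R/r)^2\chi(r)\quad\text{for }1\le r\le R.
\end{equation}

\begin{Lem}\label{L:G}
For all $r\ge1$ and $z\in\Z^d$,
\begin{gather}
G(x)\le Cr^{-d}\chi(r)\quad\text{whenever }|x|\ge r,\label{eq:G1}\\
(1-C|z|/r)\,\chi(r)\le\sum_{x\in\Lambda_r}G(z,x)\le\chi(r),\label{eq:G2}\\
cr^d\chi(r)\le V(r)\le Cr^d\chi(r),\label{eq:G3}\\
T(r):=\sum_{x,y,t\in\Lambda_r}U(0,x,y,t)\le Cr^d\chi(r)^2g(2r).\label{eq:T}
\end{gather}
\end{Lem}

\begin{proof}
If $|x|\ge r\ge|y|_1$, then $G(x)\le G(|x|e_1)\le G(|y|_1e_1)\le G(y)$. Summing over $y$ gives \eqref{eq:G1}.

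The sum of an even function, non-increasing in absolute value of its argument, over an interval of given odd length is largest when the interval is centred. Applying this one coordinate at a time gives the upper bound in \eqref{eq:G2}. For the lower bound let $n=\lfloor r\rfloor$ and $s=|z|$, and assume $s<n$, as the bound is trivial otherwise. The sum is at least $\sum_{x\in\Lambda_{n-s}}G(x)$. For each $i$, the sum of $G$ over the slab $\{x\in\Lambda_n:x_i=k\}$ is non-increasing in $|k|$. Hence the $2s$ outermost slabs carry at most a fraction $s/n$ of $\chi(r)$, and a union bound over $i$ concludes.

The upper bound in \eqref{eq:G3} follows from \eqref{eq:G2}. The lower bound follows from $V(r)\ge|\Lambda_{r/2}|\chi(r/2)$ and \eqref{eq:sliding}. Finally, translation invariance and \eqref{eq:gU} give $|\Lambda_r|T(r)\le g(2r)V(2r)^2$, and \eqref{eq:T} follows from \eqref{eq:G3} and \eqref{eq:sliding}.
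\end{proof}

\subsection{Random currents}

A \emph{current} on a finite graph $H$ is a function $\n:E(H)\to\{0,1,2,\dots\}$. Its weight is $\prod_e\beta^{\n_e}/\n_e!$, and its \emph{sources} are the vertices at which the sum of $\n$ over the incident edges is odd. When $G_H(x,y)>0$, let $\bP_H^{xy}$ be the law proportional to the weight on currents with source set $\{x\}\triangle\{y\}$. We write $\bP_H^{\emptyset}$ when there are no sources. Under $\bP_H^{xy,zt}=\bP_H^{xy}\otimes\bP_H^{zt}$ the two currents are denoted by $\n_1,\n_2$. We write $x\lr z$ if $x$ and $z$ are joined by a path of edges on which $\n_1+\n_2>0$, and we set $\mathcal C(x)=\{z:x\lr z\}$.

We recall three standard facts, see \cite{Aiz,ADC}. They hold for all points in one connected component of $H$, distinct or not. First, by the switching lemma, for every event $F$ depending on $\n_1+\n_2$,
\begin{equation}\label{eq:switch}
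G_H(a,b)\,\bP_H^{ab,\emptyset}[F,\,a\lr z]=G_H(a,z)G_H(z,b)\,\bP_H^{az,zb}[F].
\end{equation}
Second,
\begin{equation}\label{eq:U}
U_H(x,y,z,t)=2G_H(x,y)G_H(z,t)\,\bP_H^{xy,zt}[x\lr z].
\end{equation}
Third, let $\xi$ be the set of edges on which the current is odd, let $\partial\xi$ be the set of vertices of odd degree in $\xi$, and put $\theta=\tanh\beta$ and $Z_H=\sum_{\partial\xi=\emptyset}\theta^{|\xi|}$. Then
\begin{equation}\label{eq:odd}
G_H(x,y)\,\bP_H^{xy}[\xi]=Z_H^{-1}\theta^{|\xi|}\,1\big\{\partial\xi=\{x\}\triangle\{y\}\big\}.
\end{equation}
Given $\xi$, the other edges carry a positive current independently with probability $1-1/\cosh\beta$.

We will also decompose according to the value $A$ of a cluster. No current flows between $A$ and its complement, so the weights factorize. A pair of sources $z,t$ outside $A$ multiplies the factor coming from $H\setminus A$ by $G_{H\setminus A}(z,t)$. For instance,
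\[
G_H(z,t)\,\bP_H^{xy,zt}[x\not\lr z]=\bE_H^{xy,\emptyset}\big[G_{H\setminus\mathcal C(x)}(z,t)\big].
\]
Combined with \eqref{eq:U}, this gives
\begin{equation}\label{eq:deficit}
G_H(z,t)-\bE_H^{xy,\emptyset}\big[G_{H\setminus\mathcal C(x)}(z,t)\big]=\frac{U_H(x,y,z,t)}{2G_H(x,y)}.
\end{equation}
The law of $\mathcal C(x)$ in \eqref{eq:deficit} does not depend on $z$ and $t$.

\subsection{A second moment inequality}

The next lemma is \cite[Proposition~A.3]{ADC}. We include the proof because we will use it on arbitrary subgraphs.

\begin{Lem}\label{L:twopt}
If $H$ is finite and $G_H(a,b)>0$, then for all $z,z'$,
\begin{multline*}
G_H(a,b)\,\bP_H^{ab,\emptyset}[a\lr z,\ a\lr z']\\
\le G_H(a,z)G_H(z,z')G_H(z',b)+G_H(a,z')G_H(z',z)G_H(z,b).
\end{multline*}
\end{Lem}

\begin{proof}
We may assume that $z$ and $z'$ lie in the component of $a$ in $H$. By \eqref{eq:switch}, the left-hand side equals $G_H(a,z)G_H(z,b)\,\bP_H^{az,zb}[z\lr z']$. Put
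\[
\varphi=\frac{G_{H\setminus\mathcal C(z')}(a,z)}{G_H(a,z)}\in[0,1],\qquad
\psi=\frac{G_{H\setminus\mathcal C(z')}(z,b)}{G_H(z,b)}\in[0,1].
\]
Decomposing according to $\mathcal C(z')$, we see that the probabilities of $\{z\not\lr z'\}$ under $\bP_H^{az,zb}$, $\bP_H^{az,\emptyset}$ and $\bP_H^{\emptyset,zb}$ are the expectations under $\bP_H^{\emptyset,\emptyset}$ of $\varphi\psi$, $\varphi$ and $\psi$, respectively. Since $1-\varphi\psi\le(1-\varphi)+(1-\psi)$,
\begin{align*}
\bP_H^{az,zb}[z\lr z']&\le\bP_H^{az,\emptyset}[z\lr z']+\bP_H^{\emptyset,zb}[z\lr z']\\
&=\frac{G_H(a,z')G_H(z',z)}{G_H(a,z)}+\frac{G_H(z,z')G_H(z',b)}{G_H(z,b)},
\end{align*}
where the equality is \eqref{eq:switch} again.
\end{proof}

\begin{Lem}\label{L:second}
For every finite subgraph $H$, all $a,b\in\Z^d$ and all $w:\Z^d\to[0,\infty)$,
\begin{multline}\label{eq:second}
G_H(a,b)\ge2\sum_zG_H(a,z)w(z)G_H(z,b)\\
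-2\sum_{z,z'}G_H(a,z)w(z)G_H(z,z')w(z')G_H(z',b).
\end{multline}
\end{Lem}

\begin{proof}
If $G_H(a,b)=0$, all terms vanish. Otherwise let $N=\sum_zw(z)1\{a\lr z\}$ and take the expectation of $1\ge2N-N^2$ under $\bP_H^{ab,\emptyset}$. The first moment is given by \eqref{eq:switch}, and the second is bounded by Lemma~\ref{L:twopt}.
\end{proof}

\section{Avoidance across scales}\label{sec:avoid}

For $v\in\Z^d$ and $R,S\ge1$, define
\begin{equation}\label{eq:h}
h_v(R,S)=\frac{1}{2\chi(R)\chi(S)}\sum_{x\in\Lambda_R}\sum_{y\in\Lambda_S}U(0,x,v,v+y)\in[0,1].
\end{equation}
In view of \eqref{eq:U}, this is the probability that two currents issued from $0$ and $v$, with random targets at scales $R$ and $S$, are connected. By translation invariance, $h_v(R,S)=h_{-v}(S,R)$. The main result of this section is the following.

\begin{Prop}\label{P:avoid}
Assume \eqref{eq:P}, and assume that
\begin{equation}\label{eq:small}
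g(r)\le r^{-(d+3)\delta}\quad\text{for all large }r.
\end{equation}
Then there is an integer $L$ with the following property. For every $r\ge L$ there is $v\in\Lambda_L$ with $h_v(r,r)\le\frac12$.
\end{Prop}

The point is that $L$ does not depend on $r$. We assume \eqref{eq:P} for the rest of this section, and we start by choosing intermediate scales. Given a large $R$, let
\[
K=\big\lceil\sqrt{\log R}\,\big\rceil,\qquad\ell_0=R^{1-\delta},
\]
and for $1\le k\le K$ let $\ell_k$ be the smallest integer such that
\begin{equation}\label{eq:ellk}
\chi(\ell_k)\ge K^4\chi(\ell_{k-1}).
\end{equation}
These integers exist because $\chi$ is unbounded under \eqref{eq:P}. By minimality and \eqref{eq:sliding}, $\chi(\ell_k)\le CK^4\chi(\ell_{k-1})$. Since $(CK^4)^K=R^{o(1)}$, condition \eqref{eq:P} gives $\chi(\ell_K)\le R^{-\kappa+o(1)}\chi(R)$. Using \eqref{eq:sliding} once more, we obtain for large $R$ that
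\begin{equation}\label{eq:window}
R^{1-\delta}<\ell_1<\dots<\ell_K\le R^{1-\kappa/3}\le R/K.
\end{equation}
Define the weights
\[
\nu=\frac{1_{\Lambda_R}}{\chi(R)},\qquad w_k=\frac{1_{\Lambda_{\ell_k}}}{\chi(\ell_k)},\qquad
w=\frac1K\sum_{k=1}^Kw_k,\qquad p_k=\frac{2k-1}{K^2}.
\]
Note that $\sum_{k=1}^Kp_k=1$. We write $(Gf)(z)=\sum_bG(z,b)f(b)$, and similarly for other kernels. By \eqref{eq:G2},
\begin{equation}\label{eq:le1}
G\nu\le1\quad\text{and}\quad Gw_k\le1\quad\text{everywhere}.
\end{equation}
For a finite subgraph $H$, let
\[
\Delta_H=G-G_H\ge0,\qquad D_H(\ell)=\frac1{\chi(\ell)}\sum_{z\in\Lambda_\ell}\Delta_H(0,z)\in[0,1].
\]
Thus $D_H(\ell)$ is the fraction of the two-point function from $0$ to scale $\ell$ that is lost in $H$. The next lemma is deterministic.

\begin{Lem}\label{L:det}
For all large $R$ and every finite subgraph $H$,
\begin{equation}\label{eq:det}
D_H(R)\le\sum_{k=1}^Kp_kD_H(\ell_k)+\frac CK+2\sum_zG(z)w(z)(\Delta_H\nu)(z).
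\end{equation}
\end{Lem}

\begin{proof}
Apply \eqref{eq:second} with $a=0$, multiply by $\nu(b)$ and sum over $b$. In the last term use $G_H\nu\le1$ and $G_H(z,z')\le G(z,z')$. This gives
\[
1-D_H(R)\ge2\sum_zG_H(0,z)w(z)\big[(G_H\nu)(z)-(Gw)(z)\big].
\]
On the support of $w$ we have $|z|\le R/K$ by \eqref{eq:window}. Hence \eqref{eq:G2} yields $G_H\nu\ge1-C/K-\Delta_H\nu$ there. Since $G_H(0,z)\le G(z)$ and $\sum_zG(z)w(z)=1$,
\begin{equation}\label{eq:det1}
1-D_H(R)\ge\frac2K\sum_{k=1}^KI_k-\frac CK-2\sum_zG(z)w(z)(\Delta_H\nu)(z),
\end{equation}
where
\[
I_k=\sum_zG_H(0,z)w_k(z)\big[1-(Gw)(z)\big].
\]
All terms of $I_k$ are non-negative by \eqref{eq:le1}.

Let $1\le j<k$ and $|z|>K\ell_{k-1}$. Every point of $\Lambda_{\ell_j}$ is at distance at least $K\ell_j/2$ from $z$. By \eqref{eq:G1}, \eqref{eq:sliding} and $d\ge3$,
\[
(Gw_j)(z)\le\frac{C\ell_j^d}{\chi(\ell_j)}\cdot\frac{\chi(K\ell_j)}{(K\ell_j)^d}\le CK^{2-d}\le\frac CK.
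\]
Using \eqref{eq:le1} for the indices $j\ge k$, we get
\[
1-(Gw)(z)\ge\frac{k-1}{K}-\frac CK\quad\text{for }|z|>K\ell_{k-1}.
\]
The remaining points carry little weight. Indeed, by \eqref{eq:sliding} and \eqref{eq:ellk},
\[
\sum_{|z|\le K\ell_{k-1}}G_H(0,z)w_k(z)\le\frac{\chi(K\ell_{k-1})}{\chi(\ell_k)}\le\frac{C}{K^2}.
\]
As $\sum_zG_H(0,z)w_k(z)=1-D_H(\ell_k)\le1$, it follows that
\[
I_k\ge\frac{k-1}{K}\big(1-D_H(\ell_k)\big)-\frac CK\ge\frac{Kp_k}{2}\big(1-D_H(\ell_k)\big)-\frac{C'}{K}.
\]
Inserting this in \eqref{eq:det1} and using $\sum_kp_k=1$ proves \eqref{eq:det}.
\end{proof}

We now let $H$ be the complement of the cluster of the other current. The last term of \eqref{eq:det} then no longer involves a source at the origin, and it can be bounded in terms of $g$.

\begin{Lem}\label{L:step}
For all large $R$, all $S\in[R^{1-\delta},R]$ and all $v\in\Lambda_R$,
\begin{equation}\label{eq:step}
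h_v(R,S)\le\sum_{k=1}^Kp_kh_v(\ell_k,S)+\frac{C}{\sqrt{\log R}}+CR^{(d+2)\delta}g(4R).
\end{equation}
\end{Lem}

\begin{proof}
Fix $y\in\Lambda_S$ and a large box $\Lambda$. Let $H=\Lambda\setminus\mathcal C(v)$ under $\bP_\Lambda^{v(v+y),\emptyset}$. By \eqref{eq:deficit}, for all $z,b$, the expectation of $\Delta_H(z,b)$ tends to
\[
\frac{U(z,b,v,v+y)}{2G(y)}\qquad\text{as }\Lambda\uparrow\Z^d.
\]
Take expectations in \eqref{eq:det}, whose sums are finite, and let $\Lambda\uparrow\Z^d$. Then multiply by $G(y)/\chi(S)$ and sum over $y\in\Lambda_S$. Recalling \eqref{eq:h}, we obtain
\begin{equation}\label{eq:step1}
h_v(R,S)\le\sum_{k=1}^Kp_kh_v(\ell_k,S)+\frac CK+2\sum_zG(z)w(z)e(z),
\end{equation}
where
\[
e(z)=\frac1{2\chi(R)\chi(S)}\sum_{b\in\Lambda_R}\sum_{y\in\Lambda_S}U(z,b,v,v+y).
\]

We have two bounds on $e$. First, $e\le1$, by $U(z,b,v,v+y)\le2G(z,b)G(y)$ and \eqref{eq:G2}. Second, translating by $-v$ and using \eqref{eq:T}, \eqref{eq:sliding} and $S\ge R^{1-\delta}$,
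\[
\sum_{z\in\Lambda_R}e(z)\le\frac{T(2R)}{2\chi(R)\chi(S)}\le CR^{d+2\delta}g(4R).
\]
We use the first bound for $|z|\le\ell_0$ and the second for $|z|>\ell_0$. In the latter range, \eqref{eq:G1} gives $G(z)w_k(z)\le C\ell_0^{-d}$. Therefore, for every $1\le k\le K$,
\[
\sum_zG(z)w_k(z)e(z)\le\frac{\chi(\ell_0)}{\chi(\ell_k)}+C\ell_0^{-d}R^{d+2\delta}g(4R)\le K^{-4}+CR^{(d+2)\delta}g(4R).
\]
Averaging over $k$ and inserting the result in \eqref{eq:step1} gives \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:avoid}]
Let $L$ be a large integer, and let $h(R,S)$ be the average of $h_v(R,S)$ over $v\in\Lambda_L$. Then $h(R,S)=h(S,R)$. Call a pair of scales \emph{balanced} if it can be written $(R,S)$ with $R^{1-\delta}\le S\le R$.

Let $(R,S)$ be balanced with $R>L$. Average \eqref{eq:step} over $v\in\Lambda_L$, use \eqref{eq:small}, and choose the index $k$ that maximizes $h(\ell_k,S)$. By \eqref{eq:window}, we find $\ell\in[R^{1-\delta},R^{1-\kappa/3}]$ such that
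\begin{equation}\label{eq:rec}
h(R,S)\le h(\ell,S)+\frac{C}{\sqrt{\log R}}.
\end{equation}
Both $\ell$ and $S$ lie in $[R^{1-\delta},R]$, so the new pair is again balanced.

Start from $(r,r)$ with $r\ge L$, and apply \eqref{eq:rec} to the larger entry for as long as it exceeds $L$. Let $R_1\ge R_2\ge\dots>L$ be the entries replaced in this way. Two consecutive steps bring both entries below $R_i^{1-\kappa/3}$, so
\[
\log R_{i+2}\le(1-\kappa/3)\log R_i.
\]
Hence the procedure stops, and $\sum_i(\log R_i)^{-1/2}\le C(\log L)^{-1/2}$.

The final pair $(R',S')$ has both entries in $[L^{1-\delta},L]$. For this pair the average over $v$ puts all four points in general position. By \eqref{eq:T}, \eqref{eq:sliding} and \eqref{eq:small},
\[
h(R',S')\le\frac{T(2L)}{2|\Lambda_L|\,\chi(L^{1-\delta})^2}\le CL^{4\delta}g(4L)\le CL^{-\delta}.
\]
Altogether,
\[
h(r,r)\le CL^{-\delta}+C(\log L)^{-1/2}\quad\text{for all }r\ge L,
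\]
with $C$ independent of $r$ and $L$. Fix $L$ so that the right-hand side is at most $\frac12$. Then $h_v(r,r)\le\frac12$ for some $v\in\Lambda_L$.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

We first turn two currents that avoid each other into one current that visits a given box. For a current with sources $x,y$ and odd part $\xi$, let
\[
A_u=\{x\text{ is joined to }u+\Lambda_L\text{ by a path in }\xi\}.
\]
The path may have length zero.

\begin{Lem}\label{L:join}
Let $\Lambda$ be a box containing $x$, $y$ and $u+\Lambda_L$, and let $u'\in u+\Lambda_L$. Then
\[
G_\Lambda(x,y)\,\bP_\Lambda^{xy}[A_u]\ge\theta^{dL}\Big(G_\Lambda(x,u)G_\Lambda(u',y)-\tfrac12U_\Lambda(x,u,u',y)\Big).
\]
\end{Lem}

\begin{proof}
Call $W$ the expression in parentheses. By \eqref{eq:deficit},
\[
W=G_\Lambda(x,u)\,\bE_\Lambda^{xu,\emptyset}\big[G_{\Lambda\setminus\mathcal C(x)}(u',y)\big].
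\]
Let $F$ be the connected component of $x$ in the odd part of $\n_1$. It contains $u$, and its vertices belong to $\mathcal C(x)$. By Griffiths' inequality we may replace $\mathcal C(x)$ by the vertex set of $F$ in an upper bound. Write $\Lambda\setminus F$ for the graph with these vertices deleted, and $|F|$ for the number of edges of $F$. By \eqref{eq:odd},
\[
W\le Z_\Lambda^{-1}\sum_F\theta^{|F|}Z_{\Lambda\setminus F}\,G_{\Lambda\setminus F}(u',y).
\]
By \eqref{eq:odd} in $\Lambda\setminus F$, the last two factors are the sum of $\theta^{|\xi'|}$ over the edge sets $\xi'$ of $\Lambda\setminus F$ with $\partial\xi'=\{u'\}\triangle\{y\}$. The union $\xi=F\cup\xi'$ determines $F$ and $\xi'$. Hence
\[
W\le Z_\Lambda^{-1}\sum_{\xi}\theta^{|\xi|},
\]
where $\xi$ ranges over the edge sets with $\partial\xi=\{x\}\triangle\{u\}\triangle\{u'\}\triangle\{y\}$ in which $x$ is joined to $u$.

Fix a path $\pi$ from $u$ to $u'$ inside $u+\Lambda_L$ with at most $dL$ edges. The map $\xi\mapsto\xi\triangle\pi$ is injective, multiplies the weight by at least $\theta^{dL}$, and produces the boundary $\{x\}\triangle\{y\}$. It does not alter a path from $x$ before that path first enters $u+\Lambda_L$. So its image lies in $A_u$, and \eqref{eq:odd} concludes the proof.
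\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that (i) fails, so that \eqref{eq:small} holds. Take $L$ from Proposition~\ref{P:avoid}, let $r\ge L$, and let $v\in\Lambda_L$ satisfy $h_v(r,r)\le\frac12$. For a large box $\Lambda$, consider the finite measure $\mu$ on triples $(x,y,\xi)$ given by
\[
\mu(x,y,\xi)=1\{x,y\in\Lambda_{3r}\}\,G_\Lambda(x,y)\,\bP_\Lambda^{xy}[\xi].
\]

Let $u\in\Lambda_r$. Sum the inequality of Lemma~\ref{L:join}, with $u'=u+v$, over $x\in u+\Lambda_r$ and $y\in u'+\Lambda_r$. These points lie in $\Lambda_{3r}$. As $\Lambda\uparrow\Z^d$, the sum of the right-hand sides tends to $\theta^{dL}\chi(r)^2(1-h_v(r,r))$. Thus, once $\Lambda$ is large enough,
\begin{equation}\label{eq:first}
\mu(A_u)\ge c_L\chi(r)^2\quad\text{for all }u\in\Lambda_r.
\end{equation}

For the second moment, add an independent current without sources. This can only enlarge the cluster of $x$. By a union bound, Lemma~\ref{L:twopt} and \eqref{eq:G2}, for $u_1,u_2\in\Lambda_r$,
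\[
\mu(A_{u_1}\cap A_{u_2})\le2\chi(3r)^2\sum_{z\in u_1+\Lambda_L}\ \sum_{z'\in u_2+\Lambda_L}G(z,z').
\]
All points $z,z'$ that occur here lie in $\Lambda_{2r}$. By the Cauchy--Schwarz inequality and \eqref{eq:sliding},
\begin{equation}\label{eq:secondmom}
\sum_{u_1,u_2\in\Lambda_r}\mu(A_{u_1}\cap A_{u_2})^2\le C_L\,\chi(r)^4\,r^dB(4r).
\end{equation}

Under $\mu\otimes\mu$, let $N$ be the number of $u\in\Lambda_r$ such that $A_u$ occurs in both coordinates. The integral of $N$ is $\sum_u\mu(A_u)^2$, and the integral of $N^2$ is the left-hand side of \eqref{eq:secondmom}. By Cauchy--Schwarz and \eqref{eq:first},
\begin{equation}\label{eq:N}
(\mu\otimes\mu)(N>0)\ge c_L\frac{\big(r^d\chi(r)^4\big)^2}{\chi(r)^4r^dB(4r)}=c_L\frac{r^d\chi(r)^4}{B(4r)}.
\end{equation}

On $\{N>0\}$, choose one such $u$ as a function of the sources and the two odd parts. Conditionally on these, with probability at least $c_L$ the first current is positive on every edge of $u+\Lambda_L$; see the sentence after \eqref{eq:odd}. In that case the sources of the two currents are connected. By \eqref{eq:U},
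\[
\sum_{x,y,z,t\in\Lambda_{3r}}U_\Lambda(x,y,z,t)\ge c_L\,(\mu\otimes\mu)(N>0).
\]
Insert \eqref{eq:N}, let $\Lambda\uparrow\Z^d$, and divide by $V(3r)^2\le Cr^{2d}\chi(r)^2$. By \eqref{eq:gU}, this is (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Let $b_k=2^{-kd}\chi(2^k)^2$ and $s_k=\sum_{j=0}^kb_j$. Summing \eqref{eq:G1} over dyadic shells, and using $b_{j+1}\le Cb_j$ from \eqref{eq:sliding}, we get $B(2^{k+2})\le Cs_k$. By \eqref{eq:bubble},
\begin{equation}\label{eq:sumb}
\sum_kb_k=\infty,
\end{equation}
and therefore $\sum_kb_k/s_k=\infty$ by the Abel--Dini theorem. If (ii) of Theorem~\ref{T:main} holds, then $g(3\cdot2^k)\ge cb_k/s_k$ for large $k$. So $\sum_kg(3\cdot2^k)=\infty$, which implies (i). Thus (i) holds in all cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:hyper}]
For $d=4$, \eqref{eq:lower4} and \eqref{eq:sliding} give \eqref{eq:eta} with $\eta=0$. For $d=3$, \eqref{eq:eta} and \eqref{eq:sumb} force $\eta\le\frac12$. In both cases \eqref{eq:P} holds for every $\delta\in(0,1)$. Letting $\delta\downarrow0$ in Corollary~\ref{C:main} shows that the $\limsup$ in \eqref{eq:hyper} is non-negative. It is non-positive because $g\le2$.
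\end{proof}

We now pass from spins to clusters.

\begin{proof}[Proof of Theorem~\ref{T:vol}]
By \eqref{eq:G3} and \eqref{eq:eta}, $V(r)=r^{2d_f+o(1)}$. Proposition~\ref{P:upper} and Markov's inequality give $\P(M_r>r^{d_f+\eps})\to0$. It remains to prove the lower bound along a sequence of scales.

Fix $s\in(0,1)$. By Theorem~\ref{T:hyper} there are arbitrarily large $r$ with $g(r)\ge r^{-s/8}$, and we consider such an $r$. Let $n=\lfloor r^s\rfloor$, and for $1\le i\le n$ let
\[
Q_i=3i\lceil r^{1+s}\rceil e_1+\Lambda_r.
\]
These boxes are at distance at least $r^{1+s}$ from each other and are contained in $\Lambda_{r'}$, where $r'=7r^{1+2s}$. For a cluster $\K$ set
\[
m_i(\K)=\frac{|\K\cap Q_i|}{\sqrt{V(r)}},\qquad Y_i=\sum_\K m_i(\K)^4,\qquad Z_i=\sum_\K m_i(\K)^2.
\]
The normalized spin sum $S_i=V(r)^{-1/2}\sum_{x\in Q_i}\sigma_x$ is the sum of the $m_i(\K)$ with independent signs. Its second and fourth moments given the clusters are $Z_i$ and $3Z_i^2-2Y_i$. Hence $\E[Z_i]=1$ and
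\begin{equation}\label{eq:EY}
2\,\E[Y_i]=g(r)+3\operatorname{Var}(Z_i)\ge r^{-s/8}.
\end{equation}
By Jensen's inequality and Newman's Gaussian bound on moments \cite{New},
\begin{equation}\label{eq:mom}
\E[Z_i^k]\le\langle S_i^{2k}\rangle\le(2k-1)!!\quad\text{for all }k\ge1.
\end{equation}

Next we bound covariances. For a finite non-empty set $A$, let $E_A$ be the event that $A$ lies in one cluster. Given that cluster, the rest of the configuration is an FK percolation with free boundary conditions on its complement, which is dominated by $\P$, see \cite{Gri}. Hence $\P(E_A\cap E_{A'}\setminus E_{A\cup A'})\le\P(E_A)\P(E_{A'})$, that is,
\[
\operatorname{Cov}(1_{E_A},1_{E_{A'}})\le\P(E_{A\cup A'}).
\]
Sum this over the quadruples of points in $Q_i$ and in $Q_j$, and apply Cauchy--Schwarz:
\[
\operatorname{Cov}(Y_i,Y_j)\le\E\Big[\sum_\K(m_im_j)^4\Big]\le\E\Big[\sum_\K m_im_j\Big]^{1/2}\,\E\Big[\sum_\K(m_im_j)^7\Big]^{1/2}.
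\]
The last factor is bounded, by \eqref{eq:mom} and $\sum_\K(m_im_j)^7\le(Z_iZ_j)^{7/2}$. For $i=j$ the first factor equals one. For $i\ne j$, \eqref{eq:G1}, \eqref{eq:sliding} and \eqref{eq:G3} give
\[
\E\Big[\sum_\K m_im_j\Big]=\frac1{V(r)}\sum_{x\in Q_i,\,y\in Q_j}G(x,y)\le Cr^{-s(d-2)}\le Cr^{-s}.
\]

Let $\bar Y$ and $\bar Z$ be the averages of $Y_i$ and $Z_i$ over $i$. We have shown that $\operatorname{Var}(\bar Y)\le Cr^{-s/2}$. By \eqref{eq:EY} and the inequalities of Chebyshev and Markov, with probability at least $1-Cr^{-s/8}$,
\[
\bar Y\ge\tfrac14r^{-s/8}\qquad\text{and}\qquad\bar Z\le r^{s/8}.
\]
Since $\bar Y\le\bar Z\,M_{r'}^2/V(r)$, on this event
\[
M_{r'}\ge\tfrac12r^{-s/8}\sqrt{V(r)}=(r')^{\frac{d_f-s/8}{1+2s}+o(1)}.
\]
For $s$ small enough in terms of $\eps$, and $r$ large, this is at least $(r')^{d_f-\eps}$. This proves \eqref{eq:vol}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:df}]
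The first claim is immediate from \eqref{eq:vol}. For the second, Proposition~\ref{P:upper} gives $\E[M_r]\le r^{d_f+o(1)}$, and \eqref{eq:vol} gives $\E[M_r]\ge\frac12r^{d_f-\eps}$ for arbitrarily large $r$.
\end{proof}

\begin{Rk}\label{R:final}\leavevmode
\begin{enumerate}
\item[1)] \emph{An unconditional statement on $\Z^3$.} Let $\alpha_-$ and $\alpha_+$ be the $\liminf$ and the $\limsup$ of $\log\chi(r)/\log r$. Then $\frac32\le\alpha_+\le2$ by \eqref{eq:sumb} and \eqref{eq:sliding}. Condition \eqref{eq:P} holds as soon as $\alpha_->(1-\delta)\alpha_+$, and $\alpha_->0$ by the polynomial lower bounds on $G$ in \cite{DCP}. Corollary~\ref{C:main} therefore gives, with no assumption,
\[
\limsup_{r\to\infty}\frac{\log g(r)}{\log r}\ge-6\Big(1-\frac{\alpha_-}{\alpha_+}\Big).
\]

\item[2)] \emph{The mean-field regime.} For $d\ge5$, $G(x)$ is of order $|x|^{2-d}$ by \cite{DCP}, so \eqref{eq:P} holds for every $\delta$. The bound $g(r)\le Cr^{4-d}$ of \cite{Aiz,Fro} rules out alternative (i) of Theorem~\ref{T:main} when $\delta$ is small. Alternative (ii) then gives the matching lower bound $g(r)\ge cr^{4-d}$ for large $r$.

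\item[3)] \emph{Lee--Yang zeros.} By \cite{New}, $\langle e^{zX_r}\rangle=\prod_j(1+z^2/a_j^2)$ with $0<a_1\le a_2\le\dots$. Expanding at $z=0$ gives $\sum_ja_j^{-2}=V(r)/2$ and $\sum_ja_j^{-4}=g(r)V(r)^2/12$. Hence
\[
g(r)V(r)/6\le a_1^{-2}\le V(r)/2.
\]
Under the assumptions of Theorem~\ref{T:hyper}, the first zero thus satisfies $a_1=r^{-d_f+o(1)}$ along a sequence of scales.

\item[4)] \emph{Open problems.} The errors in \eqref{eq:rec} have to be summable, so the argument does not exclude that $g(r)$ tends to zero slowly. For $d=4$ this does happen \cite{ADC}, while for $d=3$ it is expected not to. It also remains open to prove \eqref{eq:vol} and \eqref{eq:hyper} at all scales, to remove \eqref{eq:P} when $d=3$, and to prove the versions of these relations for $\beta\uparrow\beta_c$.
\end{enumerate}
\end{Rk}

\end{document}
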